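\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,lmodern}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corl}[theo]{Corollary}
\newtheorem{smallclaim}{Claim}[theo]
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{ques}[theo]{Question}
\newtheorem{remk}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}_\omega}
\newcommand{\cM}{\mathcal{M}_\omega}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\tr}{tr}
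\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fub}{Fub}
\newcommand{\defeq}{\coloneqq}
\newcommand{\emphd}[1]{\textbf{#1}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Tensor Products of MF Algebras Need Not Be MF}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A separable C*-algebra is MF if it can be approximated by matrices in the operator norm. Blackadar and Kirchberg, who introduced this class, showed that the minimal tensor product of two MF algebras is MF when one of them is nuclear. We prove that, without such an assumption, the product can contain anything: every separable C*-algebra $D$ embeds in $A \otimes A$ for some unital MF algebra $A$. Moreover, $A$ can be taken simple precisely when $D$ embeds in an ultrapower of the hyperfinite $\mathrm{II}_1$ factor. It follows that the MF property is not preserved by minimal tensor products, even among simple unital algebras with a unique tracial state.
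\end{abstract}

\maketitle

\section{Introduction}

\noindent All tensor products of C*-algebras below are minimal, and an \emphd{embedding} is an injective $*$-homomorphism, not necessarily unital. Our subject is the class of \emphd{MF algebras}. A separable C*-algebra belongs to this class if, for some positive integers $k_n$, it embeds in
\[
	\prod_n M_{k_n} \Big/ \bigoplus_n M_{k_n}.
\]

The definition is due to Blackadar and Kirchberg \cite{BK}. Informally, it asks that the norms of finitely many polynomials in finitely many elements of the algebra can be reproduced by matrices, to any accuracy (see \S\ref{subsec:MF}). Quasidiagonal algebras are MF, and so is the reduced C*-algebra $C^*_r(F_2)$ of the free group, by a theorem of Haagerup and Thorbj{\o}rnsen \cite{HT}. Much of the current interest in the property comes from strong convergence of random matrices, surveyed in \cite{vH}. A unital MF algebra is stably finite and has a tracial state.

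If matrices $x_n$ approximate $A$ and matrices $y_n$ approximate $B$, then $x_n \otimes 1$ and $1 \otimes y_n$ approximate, along a subsequence, \emph{some} C*-completion of the algebraic tensor product of $A$ and $B$. Hence $A \otimes B$ is MF if one of the factors is nuclear. The general case was left open.

\begin{ques}[{cf.\ \cite[\S3.3]{BK} and \cite[\S V.4.3]{Bla}}]\label{ques:main}
	If $A$ and $B$ are MF, must $A \otimes B$ be MF?
\end{ques}

The answer remains positive if one factor is exact (cf.\ \cite[Lemma 2.18]{vH}) or quasidiagonal. It is known that $x_n \otimes 1$ and $1 \otimes y_n$ can produce a norm larger than the minimal one (see \cite[\S2]{vH}), but this does not rule out other approximations. Two recent results on stable finiteness come closer. Ozawa \cite{Oz} constructed a unital MF algebra $A$ such that $A \otimes \cR$ contains a nonunitary isometry, where $\cR$ is the hyperfinite $\mathrm{II}_1$ factor. That theorem does not provide matrix approximations for the second factor. The counterexample to Kaplansky's quasitrace conjecture in \cite{OAI} yields two simple unital stably finite algebras with a properly infinite tensor product. One of them necessarily has no tracial state, and so is not MF.

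We answer Question~\ref{ques:main} in the negative. In fact, we determine which separable algebras occur inside tensor products of MF algebras, and which occur when the factors are simple and unital. Let $\cR^\omega$ be the tracial ultrapower of $\cR$ along a free ultrafilter $\omega$ on $\N$.

\begin{theo}\label{theo:main}
	There is a separable simple unital MF algebra $B$ with a unique tracial state such that the following holds for every separable C*-algebra $D$.
	\begin{enumerate}[label={\normalfont(\arabic*)}]
		\item\label{item:all} There is a separable unital MF algebra $A$ containing $B$ such that $D$ embeds in $A \otimes B$, and hence in $A \otimes A$.
		\item\label{item:simple} The algebra $A$ can be chosen simple if and only if $D$ embeds in $\cR^\omega$. In that case it can also be chosen to have a unique tracial state.
	\end{enumerate}
\end{theo}

The embedding in \ref{item:all} cannot always be unital, since $A \otimes B$ has a tracial state. Suitable choices of $D$ give two kinds of counterexamples.

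\begin{corl}\label{corl:main}
	\leavevmode
	\begin{enumerate}[label={\normalfont(\alph*)}]
		\item\label{item:infinite} There is a separable unital MF algebra $A$ such that $A \otimes A$ contains a nonunitary isometry.
		\item\label{item:notMF} There is a separable simple unital MF algebra $A$ with a unique tracial state such that $A \otimes A$ is not MF.
	\end{enumerate}
\end{corl}
\begin{proof}
	For \ref{item:infinite}, let $D$ be generated by the unilateral shift. If $v \in A \otimes A$ is the image of the shift, then $v + 1 - v^*v$ is a nonunitary isometry.

	For \ref{item:notMF}, let $D$ be a separable subalgebra of $\cR^\omega$ with no faithful MF trace. MF traces are defined in \S\ref{subsec:MF}, and a group from \cite{Eck} supplies such a $D$ (Proposition~\ref{prop:Eckhardt}). Take $A$ from Theorem~\ref{theo:main}\ref{item:simple}. If $A \otimes A$ were MF, it would have an MF tracial state. This state would be faithful, because $A \otimes A$ is simple by Takesaki's theorem. Restricting it to $D$ gives a contradiction.
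\end{proof}

In \ref{item:notMF}, the product has a faithful trace, so the obstruction is no longer a failure of stable finiteness. As the MF property is local, \ref{item:notMF} can also be read as a statement about strong convergence. There is a finite tuple $a$ that is a strong limit of tuples of matrices, while $(a \otimes 1, 1 \otimes a)$ is not the strong limit of \emph{any} sequence of tuples of matrices. Our construction does not yield group algebras, and it leaves open whether $C^*_r(G_1 \times G_2)$ is MF whenever $C^*_r(G_1)$ and $C^*_r(G_2)$ are.

The idea of the proof comes from Bernshteyn's theorem \cite{Ber} that products of measure-preserving actions do not commute with limits. He lets a group act diagonally on $G \times G$, where $G$ is a large congruence quotient. Expansion makes the invariant sets of this action rigid, and quasirandomness keeps the balanced ones far from all unions of boundedly many rectangles. They are therefore present at every finite stage and absent from the product of the limits. We use the Hilbert space form of this phenomenon, and arrange that the vector which disappears is the kernel of a shift.

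Here is the simplest instance. Let $V_0$, $V_1$, \ldots\ be irreducible real representations of $\SL_3(\Z)$, with irreducible complexifications, whose dimensions increase with bounded ratios. The invariant vectors in the tensor square of $V_0 \oplus \cdots \oplus V_n$ are spanned by unit vectors $\xi_k \in V_k \otimes V_k$. By property (T), the projection onto them is approximated by polynomials in the generators, uniformly in $n$. Compressing a single elementary tensor by this projection, one obtains the operator
\[
	\xi_0 \mapsto \xi_1 \mapsto \cdots \mapsto \xi_n \mapsto 0.
\]
Now let $n \to \infty$ in each factor, and then take the minimal tensor product. The cokernel $\xi_0$ survives. The kernel $\xi_n$ does not, since it is almost orthogonal to all unit vectors of bounded tensor rank. What remains is a unilateral shift.

Projections that are invisible to the minimal tensor product have a long history in C*-algebra theory; see Wassermann \cite{Was} and Higson, Lafforgue, and Skandalis \cite{HLS}. The discovery that tensoring a stably finite algebra with an MF algebra can create a nonunitary isometry is Ozawa's \cite{Oz}, and his is the closest earlier work (see Remark~\ref{remk:R}). To prove Theorem~\ref{theo:main}, we give a general way of replacing both factors by MF algebras, with faithful MF traces under a suitable hypothesis, without changing the invisible part of their product. We then fit an arbitrary $D$ into that part. The second step uses approximation properties of cones due to Voiculescu \cite{Voi} and Shulman \cite{Shu}.

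Section~\ref{sec:prelim} collects the facts we need about MF algebras and MF traces. Section~\ref{sec:Fubini} describes the invisible part of a tensor product, and Section~\ref{sec:criterion} gives a condition under which it embeds in a product of MF algebras. The construction that proves Theorem~\ref{theo:main} occupies Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

We take $\N = \{0, 1, 2, \ldots\}$. Ideals are closed and two-sided, and $\kappa_I \colon E \to E/I$ is the quotient map. The bounded and the compact operators on a Hilbert space $H$ are denoted by $\B(H)$ and $\K(H)$. We use freely that tensor products of embeddings are embeddings, and that tensor products of completely positive maps are bounded and completely positive \cite[Chapter 3]{BO}.

A \emphd{trace} is a positive tracial functional of norm \emph{at most} $1$. On matrices, $\Tr$ is the sum of the diagonal entries and $\tr$ is its normalization. The norm ultrapower of a C*-algebra $A$ is denoted by $A_\omega$, and a trace $\tau$ on $A$ induces the trace $\tau_\omega((a_n)_n) \defeq \lim_\omega \tau(a_n)$ on $A_\omega$.

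We write $\cQ$ for a norm ultraproduct $\prod_\omega M_{k_n}$, with the sizes $k_n$ unspecified, and $\tr_\omega$ for its limit trace. The corresponding tracial ultraproduct is
\[
	\cM \defeq \cQ/\cN, \qquad \text{where} \qquad \cN \defeq \{x \in \cQ : \tr_\omega(x^*x) = 0\}.
\]
A separable C*-algebra embeds in $\cR^\omega$ if and only if it embeds in some $\cM$.

\subsection{MF algebras and MF traces}\label{subsec:MF}

It is convenient to use the local form of the definitions, which also makes sense for nonseparable algebras.

\begin{defn}
	A C*-algebra $A$ is \emphd{MF} if for every finite tuple $a$ in $A$, every finite set $\mathcal{W}$ of noncommutative $*$-polynomials without constant term, and every $\epsilon > 0$, there is a tuple $x$ in some matrix algebra such that
	\[
		\big|\, \|w(x)\| - \|w(a)\| \,\big| < \epsilon \qquad \text{for all } w \in \mathcal{W}.
	\]
	A trace $\tau$ on a C*-algebra $A$ is \emphd{MF} if for all such $a$, $\mathcal{W}$, and $\epsilon$, there is such a tuple $x$ with
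	\[
		\|w(x)\| < \|w(a)\| + \epsilon \quad \text{and} \quad |\tr w(x) - \tau(w(a))| < \epsilon \qquad \text{for all } w \in \mathcal{W}.
	\]
\end{defn}

For separable $A$, the first condition agrees with the one in the introduction and says that $A$ embeds in some $\cQ$. The second says that $\tau = \tr_\omega \circ\, \phi$ for a $*$-homomorphism $\phi$ from $A$ to some $\cQ$. The following standard facts are read off from these descriptions, using block diagonal sums where needed.

\begin{enumerate}[label=(M\arabic*)]
	\item\label{M:local} Both properties pass to subalgebras and to norm ultrapowers. Both can be checked on the members of an increasing sequence of subalgebras with dense union.
	\item\label{M:sums} Finite direct sums of MF algebras are MF, and so are products of matrix algebras and unitizations of MF algebras.
	\item\label{M:convex} The MF traces on $A$ form a weak$^*$-closed convex set. The composition of an MF trace with a $*$-homomorphism is an MF trace.
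	\item\label{M:faithful} A separable algebra with a faithful MF trace is MF.
	\item\label{M:unital} A separable unital MF algebra embeds unitally in some $\cQ$ (cut down by the image of the unit). In particular, it has an MF tracial state.
\end{enumerate}

We will also need to rescale MF traces.

\begin{prop}\label{prop:rescale}
	Let $\tau$ be a trace on a separable C*-algebra $A$. If $c\tau$ is MF for some $0 < c \leq 1$, then $\tau$ is MF.
\end{prop}
\begin{proof}
	Write $c\tau = \tr_\omega \circ\, \phi$ with $\phi \colon A \to \cQ$. After amplifying, we may assume that $k_n \to \infty$. Fix a strictly positive $h \in A$ and $\delta > 0$. Lift $\phi(h)$ to positive matrices $h_n$, and let $e_n$ be the spectral projection of $h_n$ for $(\delta, \infty)$. The projection $e \defeq (e_n)_n$ satisfies $e \leq \phi(\min\{h/\delta, 1\})$, so $\tr_\omega(e) \leq c$. Enlarge the $e_n$ so that $\tr_\omega(e) = c$.

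	Now $e\cQ e$ is an ultraproduct of matrix algebras with limit trace $c^{-1}\tr_\omega$, and it contains the image under $\phi$ of $A_\delta \defeq \overline{(h - \delta)_+ A (h - \delta)_+}$. Thus $\tau$ is MF on $A_\delta$. As $\delta \to 0$, these subalgebras increase and have dense union, so \ref{M:local} applies.
\end{proof}

\subsection{Cones}

The \emphd{cone} over a C*-algebra $D$ is $C_0([0,1), D)$. Any other half-open interval may be used in place of $[0,1)$.

\begin{theo}[{Voiculescu \cite{Voi}}]\label{theo:Voiculescu}
	The cone over any separable C*-algebra is quasidiagonal, and hence MF.
\end{theo}

The tracial counterpart is a special case of a result of Shulman. We include the short argument.

\begin{prop}[{cf.\ \cite{Shu}}]\label{prop:cone}
	Let $D \subseteq \cM$ be a separable C*-subalgebra, and let $\tau$ be the restriction to $D$ of the trace of $\cM$. Then $f \mapsto \tau(f(0))$ is an MF trace on $C_0([0,1), D)$.
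\end{prop}
\begin{proof}
	Choose a separable subalgebra $C \subseteq \cQ$ that maps onto $D$. There is a positive contraction $e \in \cN$ that commutes with $C$ and satisfies $ex = x$ for all $x \in C \cap \cN$. It is obtained by a diagonal argument from an approximate unit of $C \cap \cN$ that is quasicentral in $C$, as in \cite[Proposition 4.6]{KR}. The formula $g \otimes x \mapsto g(e)x$ defines a $*$-homomorphism $C_0([0,1), C) \to \cQ$. For $x \in C \cap \cN$ we have $g(e)x = g(1)x = 0$, so this map descends to $C_0([0,1), D)$. Since $e \in \cN$, we have $\tr_\omega(g(e)x) = g(0)\tr_\omega(x)$ for all $x \in C$.
\end{proof}

\subsection{Embedding in simple algebras}

Let $y$ be a finite tuple in a unital C*-algebra with a faithful tracial state $\tau$. Tuples of matrices $Y_N$ \emphd{converge strongly} to $y$ if $\|w(Y_N)\| \to \|w(y)\|$ and $\tr w(Y_N) \to \tau(w(y))$ for every $*$-polynomial $w$, constant terms allowed. We use two facts about reduced free products.

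\begin{theo}\label{theo:free}
	Let $C$ be a unital C*-algebra with a faithful tracial state. Let $A$ be its reduced free product with $C^*_r(F_2)$, and let $u$, $v \in A$ be the two free generators of $F_2$.
	\begin{enumerate}[label={\normalfont(\roman*)}]
		\item\label{item:Avitzour} {\normalfont(Avitzour \cite[\S3]{Avi})} The algebra $A$ is simple, and the free product trace is its only tracial state.
		\item\label{item:CM} {\normalfont(Collins--Male \cite[Theorem 1.4]{CM})} Suppose that tuples $Y_N$ of $N \times N$ matrices converge strongly to a tuple $y$ in $C$. If $U_N$ and $V_N$ are independent Haar random unitaries of size $N$, then almost surely $(Y_N, U_N, V_N)$ converges strongly to $(y, u, v)$.
	\end{enumerate}
\end{theo}

\begin{corl}\label{corl:simple}
	Every separable C*-algebra with a faithful MF trace embeds in a separable simple unital MF algebra with a unique tracial state.
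\end{corl}
\begin{proof}
	Let $\sigma$ be a faithful MF trace on $C$. Form $C^+$ by adjoining a new unit, and let $\tau$ be the tracial state on $C^+$ that extends $\sigma/2$. It dominates half of the character $C^+ \to \mathbb{C}$ with kernel $C$, so it is faithful. Let $A$ be the reduced free product of $(C^+, \tau)$ with $C^*_r(F_2)$. By Theorem~\ref{theo:free}\ref{item:Avitzour} and \ref{M:faithful}, it suffices to show that the trace of $A$ is MF.

	Fix a finite tuple $y$ in $C$. Choose tuples $x_j$ in $M_{k_j}$ such that
	\[
		\limsup_j \|w(x_j)\| \leq \|w(y)\| \qquad \text{and} \qquad \tr w(x_j) \to \sigma(w(y))
	\]
	for all $w$ without constant term. Let $j(N) \to \infty$ so slowly that $k_{j(N)}/N \to 0$. Let $Y_N$ be the direct sum of $\lfloor N/(2k_{j(N)}) \rfloor$ copies of $x_{j(N)}$, padded with zeros to size $N$. Along any free ultrafilter, $y \mapsto (Y_N)_N$ extends to a unital trace-preserving $*$-homomorphism from $C^*(y, 1) \subseteq C^+$ to the norm ultraproduct of the $M_N$. This map is isometric because $\tau$ is faithful. Hence $Y_N$ converges strongly to $y$. By Theorem~\ref{theo:free}\ref{item:CM}, the trace of $A$ is MF on $C^*(y, u, v)$. Now let $y$ run through the initial segments of a dense sequence in $C$, and use \ref{M:local}.
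\end{proof}

\subsection{An algebra with no faithful MF trace}

The next statement is needed only for Corollary~\ref{corl:main}\ref{item:notMF}. The group in its proof, and the use of Kazhdan projections, are taken from Eckhardt \cite[Theorem 4.3]{Eck}, where more is proved.

Recall that if a group $\Lambda$ has property (T), then $C^*(\Lambda)$ contains the \emphd{Kazhdan projection} $q_\Lambda$, which acts in every unitary representation as the projection onto the invariant vectors \cite{AW}. The groups $\SL_3(\Z)$ and $\Z^3 \rtimes \SL_3(\Z)$ have property (T) \cite[\S1.7]{BHV}.

\begin{prop}[{cf.\ \cite{Eck}}]\label{prop:Eckhardt}
	Some separable C*-subalgebra of $\cR^\omega$ has no faithful MF trace.
\end{prop}
\begin{proof}
	Let $G \defeq \Z[1/2]^3 \rtimes (\SL_3(\Z) \times \langle t \rangle)$, where $t$ acts as multiplication by $2$. Set
	\[
		\Lambda_n \defeq (2^{-n}\Z)^3 \rtimes \SL_3(\Z), \qquad \Lambda \defeq \Lambda_0, \qquad \text{and} \qquad \Delta \defeq \Big(\bigoplus_{G/\Lambda} \Z/2\Z\Big) \rtimes G.
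	\]
	We claim that $C^*_r(\Delta)$ is as required.

	The $G$-set $G/\Lambda$ can be identified with the set of all $z + 2^j\Z^3$ with $z \in \Z[1/2]^3$ and $j \in \Z$. Each $\Lambda_n$ has finite orbits on it. Thus every finitely generated subgroup of the kernel of $\Delta \to \langle t \rangle$ lies in a semidirect product of a finite group by some $\Lambda_n$, and so is residually finite. It follows that $\Delta$ is an extension of a sofic group by $\Z$. Hence $\Delta$ is sofic \cite{ES2}, and $C^*_r(\Delta)$ embeds in $\cR^\omega$ \cite{ES1}.

	Suppose that $\tau = \tr_\omega \circ\, \phi$ is faithful, where $\phi \colon C^*_r(\Delta) \to \cQ$. After cutting down by $\phi(1)$ and rescaling $\tau$, we may assume that $\phi$ is unital. Lift each $\phi(g)$, $g \in \Delta$, to unitaries $\phi_n(g)$. Conjugation by these unitaries defines a homomorphism $\alpha$ from $\Delta$ to the unitary group of $\prod_\omega \B(L^2(M_{k_n}, \tr))$. This C*-algebra is finite, and it acts faithfully on the Hilbert space ultraproduct of the $L^2(M_{k_n}, \tr)$. Since $t\Lambda t^{-1} \subsetneq \Lambda$, we have $\alpha(q_\Lambda) \leq \alpha(t)\alpha(q_\Lambda)\alpha(t)^*$, and finiteness forces equality. So every vector fixed by $t \Lambda t^{-1}$ is fixed by $\Lambda$.

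	Let $a \in \Delta$ generate the copy of $\Z/2\Z$ at the coset $t\Lambda$. It commutes with $t\Lambda t^{-1}$, so the vector $(\phi_n(a))_n$ is fixed by $\Lambda$. For $g \in \Lambda \setminus t\Lambda t^{-1}$, we obtain $\tau(|gag^{-1} - a|^2) = 0$, although $gag^{-1} \neq a$. This contradicts faithfulness.
\end{proof}

\section{Fubini ideals}\label{sec:Fubini}

\noindent The invisible part of a tensor product mentioned in the introduction is an instance of Tomiyama's Fubini product \cite{Tom}.

\begin{defn}
	Let $I$ and $J$ be ideals in C*-algebras $E$ and $F$. Their \emphd{Fubini ideal} is
	\[
		\Fub(I, E; J, F) \defeq \{z \in E \otimes F : (\kappa_I \otimes \id)(z) = 0 \text{ and } (\id \otimes \kappa_J)(z) = 0\}.
	\]
\end{defn}

This ideal contains $I \otimes J$. It may be much larger when $E$ and $F$ are not exact.

\begin{prop}\label{prop:cp}
	Let $I$, $I'$, $J$, $J'$ be ideals in $E$, $E'$, $F$, $F'$ respectively. Let $\Phi \colon E \to E'$ and $\Psi \colon F \to F'$ be completely positive maps with $\Phi(I) \subseteq I'$ and $\Psi(J) \subseteq J'$. Then $\Phi \otimes \Psi$ maps $\Fub(I, E; J, F)$ into $\Fub(I', E'; J', F')$.
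\end{prop}
\begin{proof}
	The induced map $\dot{\Phi} \colon E/I \to E'/I'$ is completely positive, since positive matrices over $E/I$ lift to positive matrices over $E$. The identity
	\[
		(\kappa_{I'} \otimes \id) \circ (\Phi \otimes \Psi) = (\dot{\Phi} \otimes \Psi) \circ (\kappa_I \otimes \id)
	\]
	holds on elementary tensors, and hence everywhere. The same applies to the second factor.
\end{proof}

Consequently, the multiplication in $E$ and $F$ can be altered considerably with no effect on the Fubini ideal.

\begin{defn}
	Let $I$ be an ideal in $E$. A \emphd{cover} of $(E, I)$ is a C*-algebra $\widehat{E}$ containing $I$ as an ideal, together with a $*$-homomorphism $\lambda \colon \widehat{E} \to E$ and a completely positive map $\theta \colon E \to \widehat{E}$, such that both maps are the identity on $I$ and $\lambda \circ \theta = \id_E$.
\end{defn}

\begin{prop}\label{prop:cover}
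	If $(\widehat{E}, \lambda, \theta)$ and $(\widehat{F}, \lambda', \theta')$ are covers of $(E, I)$ and $(F, J)$, then $\lambda \otimes \lambda'$ restricts to a $*$-isomorphism
	\[
		\Fub(I, \widehat{E}; J, \widehat{F}) \to \Fub(I, E; J, F).
	\]
\end{prop}
\begin{proof}
	By Proposition~\ref{prop:cp}, the $*$-homomorphism $\lambda \otimes \lambda'$ maps the first ideal into the second, and $\theta \otimes \theta'$ maps the second into the first. Since $(\lambda \otimes \lambda') \circ (\theta \otimes \theta') = \id$, the restriction is surjective.

	As $\lambda$ is injective on $I$, the map $(\lambda, \kappa_I) \colon \widehat{E} \to E \oplus \widehat{E}/I$ is an embedding. So is $(\lambda', \kappa_J)$. Their tensor product is an embedding
	\[
		\widehat{E} \otimes \widehat{F} \to (E \otimes F) \oplus (E \otimes \widehat{F}/J) \oplus (\widehat{E}/I \otimes F) \oplus (\widehat{E}/I \otimes \widehat{F}/J).
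	\]
	Its last three coordinates vanish on $\Fub(I, \widehat{E}; J, \widehat{F})$, so the first is injective there.
\end{proof}

\section{A criterion of embeddability}\label{sec:criterion}

\noindent We now show that a cover can inherit the approximation properties of the ideal, however badly these properties fail for the ambient algebra. The construction truncates twice: first inside the ideal, and then inside the quotient. Each step is modeled on the familiar way of writing a separable C*-algebra as a quotient of a residually finite-dimensional one (cf.\ \cite{GM}).

Recall that an ideal $I$ of $E$ is \emphd{essential} if $xI = 0$ implies $x = 0$. In that case $\|x\| = \sup\{\|xa\| : a \in I,\ \|a\| \leq 1\}$ for all $x \in E$.

\begin{theo}\label{theo:criterion}
	Let $I$ be an essential ideal in a separable C*-algebra $E$. Then $(E, I)$ has a separable cover $\widehat{E}$ with the following properties.
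	\begin{enumerate}[label={\normalfont(\arabic*)}]
		\item\label{item:coverMF} If $I$ is MF, then so is $\widehat{E}$.
		\item\label{item:covertrace} If $I$ has a faithful MF trace, then so does $\widehat{E}$.
	\end{enumerate}
\end{theo}
\begin{proof}
	Consider the bounded sequences $(x_n)_n$ in $I$ that converge strictly to some $x \in E$, meaning that $x_n a \to xa$ and $a x_n \to ax$ in norm for all $a \in I$. They form a $*$-algebra. Since $I$ is essential, the limit $x$ is unique and satisfies $\|x\| \leq \lim_\omega \|x_n\|$. Taking the limit therefore defines a $*$-homomorphism $\lambda_1 \colon \mathcal{S} \to E$, where $\mathcal{S}$ is the closure of the image of this $*$-algebra in $I_\omega$. Identify $I$ with the classes of constant sequences. For $y \in \mathcal{S}$ and $a \in I$, we have $ya = \lambda_1(y)a$ and $ay = a\lambda_1(y)$, so $I$ is an ideal of $\mathcal{S}$.

	Fix an approximate unit $(e_n)_n$ of $I$ consisting of positive contractions, and put
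	\[
		\theta_1(x) \defeq (e_n x e_n)_n \in \mathcal{S} \qquad \text{for } x \in E.
	\]
	This map is completely positive, it is the identity on $I$, and $\lambda_1 \circ \theta_1 = \id_E$. Hence the separable algebra $E_1 \defeq C^*(\theta_1(E)) \subseteq I_\omega$ is a cover of $(E, I)$.

	Next, represent $E_1/I$ faithfully on $\ell^2$, and write $\dot{y}$ for the operator corresponding to $y \in E_1$. For $n \geq 1$, let $f_n$ be the projection onto the first $n$ coordinates, and identify $f_n\B(\ell^2)f_n$ with $M_n$. Define a completely positive map
	\[
		\theta_2 \colon E_1 \to E_1 \oplus \prod_{n \geq 1} M_n, \qquad \theta_2(y) \defeq \big(y, (f_n \dot{y} f_n)_n\big),
	\]
	and set $\widehat{E} \defeq C^*(\theta_2(E_1))$. This algebra is separable and contains $\theta_2(I) = I \oplus 0$ as an ideal, which we identify with $I$. The maps $\lambda(y, (m_n)_n) \defeq \lambda_1(y)$ and $\theta \defeq \theta_2 \circ \theta_1$ make it a cover of $(E, I)$. Since $\widehat{E} \subseteq I_\omega \oplus \prod_n M_n$, statement \ref{item:coverMF} follows from \ref{M:local} and \ref{M:sums}.

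	For \ref{item:covertrace}, observe that
	\begin{equation}\label{eq:strong}
		m_n \to \dot{y} \ \text{ $*$-strongly} \qquad \text{for all } (y, (m_n)_n) \in \widehat{E}.
	\end{equation}
	Indeed, the pairs with this property form a C*-algebra that contains $\theta_2(E_1)$. Given a faithful MF trace $\tau$ on $I$, put
	\[
		\widehat{\tau}(y, (m_n)_n) \defeq \frac{1}{2}\tau_\omega(y) + \sum_{n \geq 1} 2^{-n-1}\tr(m_n).
	\]
	This is an MF trace on $\widehat{E}$, by \ref{M:local} and \ref{M:convex}. Suppose that it vanishes on a positive element $(y, (m_n)_n)$. Then every $m_n$ is zero, so $y \in I$ by \eqref{eq:strong}. Now $\tau(y) = \tau_\omega(y) = 0$ gives $y = 0$. Thus $\widehat{\tau}$ is faithful.
\end{proof}

Together with Proposition~\ref{prop:cover}, this gives our criterion. To embed $D$ in a tensor product of two MF algebras, it is enough to embed it in $\Fub(I, E; J, F)$, where $E$ and $F$ are arbitrary separable algebras and the essential ideals $I$ and $J$ are MF.

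\section{Proof of Theorem~\ref{theo:main}}\label{sec:proof}

\subsection{Expansion and quasirandomness}

From now on, $\Gamma \defeq \SL_3(\Z)$ and $q \defeq q_\Gamma$. Let $\sigma$ and $\rho$ be homomorphisms from $\Gamma$ to the unitary groups of unital C*-algebras $E$ and $F$. Then $g \mapsto \sigma(g) \otimes \rho(g)$ extends to a $*$-homomorphism $\sigma \otimes \rho \colon C^*(\Gamma) \to E \otimes F$. In particular, the projection $(\sigma \otimes \rho)(q)$ onto the diagonally invariant vectors lies in $E \otimes F$ itself, rather than just in a weak closure. This is the role of expansion. The role of quasirandomness is played by the hypothesis of the next proposition.

\begin{prop}\label{prop:invisible}
	Let $\sigma$ and $\rho$ be as above, and let $I$ be an ideal in $E$. Suppose that $(\sigma \otimes \pi)(q) \in I \otimes M_n$ for every $n$ and every unitary representation $\pi \colon \Gamma \to M_n$. Then
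	\[
		(\kappa_I \otimes \id)\big((\sigma \otimes \rho)(q)\big) = 0.
	\]
\end{prop}
\begin{proof}
	Put $\dot{\sigma} \defeq \kappa_I \circ \sigma$. Represent $E/I$ and $F$ faithfully and unitally on Hilbert spaces $X$ and $Y$. The element in question is the projection onto the $(\dot{\sigma} \otimes \rho)$-invariant vectors in $X \otimes Y$. A nonzero invariant vector would give a nonzero Hilbert--Schmidt operator $Z \colon \overline{Y} \to X$ intertwining $\overline{\rho}$ and $\dot{\sigma}$. An eigenspace of $ZZ^*$ with nonzero eigenvalue would then carry a finite-dimensional subrepresentation $\pi$ of $\dot{\sigma}$. But then $(\dot{\sigma} \otimes \overline{\pi})(q) \neq 0$, contrary to the hypothesis.
\end{proof}

Let $2 = p_0 < p_1 < \cdots$ be the primes. The group $\Gamma$ maps onto $\SL_3(\F_{p_k})$, which acts $2$-transitively on the projective plane over $\F_{p_k}$. Hence the representation $\pi_k$ of $\Gamma$ on the space $V_k$ of complex functions of mean zero on this plane is irreducible. Its dimension is $d_k \defeq p_k^2 + p_k$, and Bertrand's postulate gives
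\begin{equation}\label{eq:growth}
	d_0 = 6 \qquad \text{and} \qquad d_k < d_{k+1} \leq 4d_k.
\end{equation}
By Schur's lemma, for every finite-dimensional unitary representation $\pi$ of $\Gamma$,
\begin{equation}\label{eq:quasirandom}
	(\pi_k \otimes \pi)(q) = 0 \qquad \text{whenever } d_k > \dim \pi.
\end{equation}

Choose an orthonormal basis $v_{k,1}, \ldots, v_{k,d_k}$ of $V_k$ consisting of real functions. In this basis $\pi_k$ has real matrices. Schur's lemma now shows that $V_k \otimes V_l$ has no nonzero invariant vectors if $k \neq l$, and that the invariant vectors in $V_k \otimes V_k$ are the multiples of the unit vector
\[
	\xi_k \defeq d_k^{-1/2} \sum_{j = 1}^{d_k} v_{k,j} \otimes v_{k,j}.
\]
Define $T_k \colon V_k \to V_{k+1}$ by $T_k v_{k,j} \defeq (d_{k+1}/d_k)^{1/4} v_{k+1,j}$. Then
\begin{equation}\label{eq:overlap}
	\|T_k\| \leq \sqrt{2} \qquad \text{and} \qquad \langle (T_k \otimes T_k)\xi_k, \xi_{k+1} \rangle = 1.
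\end{equation}

\subsection{The main lemma}

The next lemma places a shift inside a Fubini ideal. We need one of the two ideals to carry a faithful bounded trace. To achieve this, we let each step of the shift move a five-dimensional tensor factor from the second side to the first. The multiplicities on the second side then decay faster than the $d_k$ grow.

\begin{lemma}\label{lemma:shift}
	There exist
	\begin{itemize}
		\item a Hilbert space $H = \bigoplus_{k \in \N} H_k$ with each $H_k$ finite-dimensional, and a separable C*-algebra $E_0$ with $\K(H) \subseteq E_0 \subseteq \B(H)$;
		\item a Hilbert space $H'$, a separable C*-algebra $F \subseteq \B(H')$, and an essential ideal $J$ of $F$ that is AF and has a faithful MF trace;
		\item a nonzero Hilbert space $L$ and isometries $u_k \colon L \to H_k \otimes H'$ for $k \in \N$,
	\end{itemize}
	such that the strongly convergent sums
	\[
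		P \defeq \sum_{k \in \N} u_k u_k^* \qquad \text{and} \qquad S \defeq \sum_{k \in \N} u_{k+1} u_k^*
	\]
	belong to $\Fub(\K(H), E_0; J, F)$.
\end{lemma}
\begin{proof}
	Let $\Omega \defeq \{1, \ldots, 5\}$ and $L \defeq \ell^2$. Fix isometries $s_i \in \B(L)$, $i \in \Omega$, with $\sum_i s_i s_i^* = 1$. For a word $\alpha = i_1 \cdots i_k \in \Omega^k$, write $|\alpha| \defeq k$ and $s_\alpha \defeq s_{i_1} \cdots s_{i_k}$; the empty word gives $s_\alpha = 1$. Put
	\[
		H_k \defeq V_k \otimes \ell^2(\Omega^k) \qquad \text{and} \qquad H' \defeq \bigoplus_{k \in \N} V_k \otimes L.
	\]
	Let $\sigma$ and $\rho$ be the representations of $\Gamma$ on $H$ and $H'$ that act as $\pi_k \otimes 1$ on the $k$th summand. For $i \in \Omega$, define $x_i \in \B(H)$ and $y_i \in \B(H')$ by
	\[
		x_i(v \otimes \delta_\alpha) \defeq T_k v \otimes \delta_{\alpha i} \qquad \text{and} \qquad y_i(v \otimes \eta) \defeq T_k v \otimes s_i^*\eta,
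	\]
	where $v \in V_k$, $\alpha \in \Omega^k$, and $\eta \in L$. These operators are bounded by \eqref{eq:overlap}.

	For $n \in \N$, let $J_n \subseteq \B(H')$ be the linear span of the operators
	\begin{equation}\label{eq:units}
		b \otimes s_\alpha s_\beta^*, \qquad \text{where } b \colon V_l \to V_k \text{ is linear and } k + |\alpha| = l + |\beta| = n.
	\end{equation}
	Finally, set
	\[
		J \defeq \overline{\textstyle\bigcup_n J_n}, \qquad E_0 \defeq C^*(\K(H), \sigma(\Gamma), x_1, \ldots, x_5), \qquad F \defeq C^*(J, \rho(\Gamma), y_1, \ldots, y_5).
	\]

	\begin{smallclaim}\label{claim:J}
		The set $J$ is an AF algebra with a faithful MF trace, and it is an essential ideal of $F$.
	\end{smallclaim}
	\begin{proof}
		For words of equal length, $s_\beta^* s_{\beta'}$ is $1$ if $\beta = \beta'$ and $0$ otherwise. So, as $b$ runs over the matrix units for the bases $(v_{k,j})_j$, the operators \eqref{eq:units} form a system of matrix units. Thus $J_n$ is a full matrix algebra of size $\sum_{k \leq n} 5^{n-k} d_k$.

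		The identity $s_\alpha s_\beta^* = \sum_i s_{\alpha i} s_{\beta i}^*$ shows that $J_n \subseteq J_{n+1}$, and that a minimal projection of $J_n$ is a sum of five minimal projections of $J_{n+1}$. The functionals $5^{-n}\Tr$ on the matrix algebras $J_n$ are therefore compatible. By \eqref{eq:growth}, their norms are at most $\sum_k 5^{-k} d_k \leq 30$. Dividing by $30$, we obtain a nonzero trace on $J$. It is MF on each $J_n$, and hence on $J$. It is faithful because $J$, as an inductive limit of full matrix algebras, is simple.

		Left multiplication by $\rho(g)$ preserves $J_n$. For an operator as in \eqref{eq:units}, we have
		\[
			y_i(b \otimes s_\alpha s_\beta^*) = T_k b \otimes s_i^* s_\alpha s_\beta^* \qquad \text{and} \qquad y_i^*(b \otimes s_\alpha s_\beta^*) = T_{k-1}^* b \otimes s_{i\alpha} s_\beta^*,
		\]
		the second product being zero if $k = 0$. The first product lies in $J_n$ if $\alpha$ is nonempty and in $J_{n+1}$ otherwise. The second lies in $J_n$. As $J$ is self-adjoint, it is an ideal of $F$. It contains the projection onto each $V_k \otimes L$, so it is essential.
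	\end{proof}

	Reordering the tensor factors, write
	\[
		H \otimes H' = \bigoplus_{k, l \in \N} (V_k \otimes V_l) \otimes \ell^2(\Omega^k) \otimes L,
	\]
	and define
	\[
		u_k \eta \defeq \xi_k \otimes \sum_{\alpha \in \Omega^k} \delta_\alpha \otimes s_\alpha^* \eta \qquad \text{for } \eta \in L.
	\]
	The map $\eta \mapsto \sum_\alpha \delta_\alpha \otimes s_\alpha^*\eta$ is a unitary from $L$ onto $\ell^2(\Omega^k) \otimes L$. Hence $u_k$ is an isometry with range $\xi_k \otimes \ell^2(\Omega^k) \otimes L \subseteq H_k \otimes H'$. These ranges together span the space of $(\sigma \otimes \rho)$-invariant vectors, so
	\[
		P = (\sigma \otimes \rho)(q) \in E_0 \otimes F.
	\]

	\begin{smallclaim}\label{claim:P}
		The projection $P$ belongs to $\Fub(\K(H), E_0; J, F)$.
	\end{smallclaim}
	\begin{proof}
		Let $\pi \colon \Gamma \to M_n$ be a unitary representation. Both $(\sigma \otimes \pi)(q)$ and $(\rho \otimes \pi)(q)$ are direct sums over $k$ of the projections $(\pi_k \otimes \pi)(q)$, tensored with the identity on $\ell^2(\Omega^k)$ or on $L$. By \eqref{eq:quasirandom}, only finitely many summands are nonzero. Therefore $(\sigma \otimes \pi)(q) \in \K(H) \otimes M_n$ and $(\rho \otimes \pi)(q) \in J \otimes M_n$. Now apply Proposition~\ref{prop:invisible} to each factor in turn.
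	\end{proof}

	Let $X \defeq \sum_{i \in \Omega} x_i \otimes y_i \in E_0 \otimes F$. Since $s_i^* s_\alpha^* = s_{\alpha i}^*$, we have
	\[
		X u_k \eta = (T_k \otimes T_k)\xi_k \otimes \sum_{\beta \in \Omega^{k+1}} \delta_\beta \otimes s_\beta^*\eta.
	\]
	By \eqref{eq:overlap}, this gives $PXu_k = u_{k+1}$ for all $k$, that is, $S = PXP$. So Claim~\ref{claim:P} places $S$ in the Fubini ideal as well.
\end{proof}

\subsection{Finishing the proof}

Keep the objects of Lemma~\ref{lemma:shift}. The shift $S$ lets us move a projection continuously off to infinity. Carrying a copy of $D$ along this path, we obtain a Fubini ideal that contains $D$, although the first of the two ideals is only a subalgebra of a cone.

\begin{lemma}\label{lemma:D}
	For every separable C*-algebra $D$, there is a separable C*-algebra $E$ with an essential MF ideal $I$ such that $D$ embeds in $\Fub(I, E; J, F)$. If $D$ embeds in $\cR^\omega$, then $I$ has a faithful MF trace.
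\end{lemma}
\begin{proof}
	Let $z_k$ be the projection of $H$ onto $H_k$. For $t \geq 0$, put
	\[
		g_k(t) \defeq \sqrt{\max\{0, 1 - |t - k|\}}, \qquad h(t) \defeq \sum_{k \in \N} g_k(t) z_k, \qquad r(t) \defeq \sum_{k \,:\, |t - k| < 1} z_k.
	\]
	Then $\sum_k g_k(t)^2 = 1$, and $g_k g_l = 0$ whenever $|k - l| \geq 2$. The contraction $h(t)$ has finite rank and support projection $r(t)$. It depends norm continuously on $t$ and tends strongly to $0$ as $t \to \infty$.

	Let $\mathcal{E}$ be the C*-algebra of bounded continuous functions $f \colon [0, \infty) \to D \otimes \K(H)$ such that
	\[
		f(t) \in D \otimes r(t)\K(H)r(t) \qquad \text{for all } t.
	\]
	Let $I$ consist of the functions in $\mathcal{E}$ that vanish at infinity. This is a separable ideal. It is essential, since it contains $\chi f^*$ for every $f \in \mathcal{E}$ and every compactly supported continuous scalar function $\chi$. It is a subalgebra of the cone over $D \otimes \K(H)$, so it is MF by Theorem~\ref{theo:Voiculescu}.

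	For $d \in D$, define $\Psi_d \colon E_0 \to \mathcal{E}$ by
	\[
		\Psi_d(x)(t) \defeq d \otimes h(t) x h(t).
	\]
	This map depends linearly on $d$, is completely positive when $d \geq 0$, and sends $\K(H)$ into $I$. Let $E \subseteq \mathcal{E}$ be the separable C*-algebra generated by $I$ and the ranges of all the $\Psi_d$. Since $D$ is spanned by its positive elements, Proposition~\ref{prop:cp} and Lemma~\ref{lemma:shift} yield a linear map
	\[
		\iota \colon D \to \Fub(I, E; J, F), \qquad \iota(d) \defeq (\Psi_d \otimes \id)(P + S + S^*).
	\]

	\begin{smallclaim}
		The map $\iota$ is an embedding.
	\end{smallclaim}
	\begin{proof}
		The $u_k$ have orthogonal ranges, so $u(t) \defeq \sum_k g_k(t) u_k$ is an isometry. Also, $(h(t) \otimes 1)u_k = g_k(t)u_k$. Writing $\ev_t$ for evaluation at $t$, we find that
		\[
			(\ev_t \otimes \id)(\iota(d)) \,=\, d \otimes \sum_{|k - l| \leq 1} g_k(t) g_l(t)\, u_k u_l^* \,=\, d \otimes u(t)u(t)^*.
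		\]
		As $u(t)u(t)^*$ is a nonzero projection, $(\ev_t \otimes \id) \circ \iota$ is an embedding for each $t$. The direct sum of the maps $\ev_t$ is faithful on $E$, so the $*$-homomorphisms $\ev_t \otimes \id$ separate the points of the minimal tensor product $E \otimes F$. It follows that $\iota$ is an injective $*$-homomorphism.
	\end{proof}

	\begin{smallclaim}
		If $D$ embeds in $\cR^\omega$, then $I$ has a faithful MF trace.
	\end{smallclaim}
	\begin{proof}
		Regard $D$ as a subalgebra of some $\cM$, and let $\tau$ be the resulting faithful trace on $D$. For each $t \geq 0$, the formula
		\[
			\tau_t(f) \defeq \frac{(\tau \otimes \Tr)(f(t))}{\Tr r(t)}
		\]
		defines a trace on $I$. We show that it is MF.

		For an integer $m > t$, let $I_m$ consist of the functions in $I$ that vanish on $[m, \infty)$. These functions take values in $D \otimes M_N$, where $M_N = \B(H_0 \oplus \cdots \oplus H_m)$. Restriction to $[t, m)$ is a $*$-homomorphism from $I_m$ to the cone $C_0([t, m), D \otimes M_N)$. Moreover, $D \otimes M_N$ lies in $\cM \otimes M_N$, which is again a tracial ultraproduct of matrix algebras. Proposition~\ref{prop:cone} therefore shows that $N^{-1}\Tr(r(t))\, \tau_t$ is MF on $I_m$. By Proposition~\ref{prop:rescale}, so is $\tau_t$. The $I_m$ increase and have dense union in $I$, so $\tau_t$ is MF on $I$.

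		Let $t_1$, $t_2$, \ldots\ be dense in $[0, \infty)$. The trace $\sum_{n \geq 1} 2^{-n}\tau_{t_n}$ is MF by \ref{M:convex}. If it vanishes on a positive $f \in I$, then $f(t_n) = 0$ for all $n$, and $f = 0$ by continuity.
	\end{proof}

	The two claims prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
	By Lemma~\ref{lemma:shift} and Theorem~\ref{theo:criterion}, the pair $(F, J)$ has a separable cover $\widehat{F}$ with a faithful MF trace. By Corollary~\ref{corl:simple}, $\widehat{F}$ embeds in a separable simple unital MF algebra $B$ with a unique tracial state. This state is MF by \ref{M:unital}, and it is faithful because $B$ is simple.

	\ref{item:all} Given $D$, take $E$ and $I$ from Lemma~\ref{lemma:D}, and let $\widehat{E}$ be the cover of $(E, I)$ from Theorem~\ref{theo:criterion}. It is separable and MF. By Proposition~\ref{prop:cover},
	\begin{equation}\label{eq:chain}
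		D \,\hookrightarrow\, \Fub(I, E; J, F) \,\cong\, \Fub(I, \widehat{E}; J, \widehat{F}) \,\subseteq\, \widehat{E} \otimes \widehat{F} \,\subseteq\, \widehat{E} \otimes B.
	\end{equation}
	So we may take $A$ to be the unitization of $\widehat{E} \oplus B$.

	\ref{item:simple} Suppose that $D$ embeds in $\cR^\omega$. Then $I$ has a faithful MF trace, and hence so do $\widehat{E}$ and $\widehat{E} \oplus B$. By Corollary~\ref{corl:simple}, the algebra $\widehat{E} \oplus B$ embeds in a separable simple unital MF algebra $A$ with a unique tracial state. By \eqref{eq:chain}, $D$ embeds in $A \otimes B$.

	Conversely, let $A_1$ and $A_2$ be any separable simple unital MF algebras. By \ref{M:unital}, each has a unital $*$-homomorphism to some $\cM$, and this map is injective by simplicity. So both embed in $\cR^\omega$, and
	\[
		A_1 \otimes A_2 \,\subseteq\, \cR^\omega \mathbin{\overline{\otimes}} \cR^\omega \,\subseteq\, (\cR \mathbin{\overline{\otimes}} \cR)^\omega \,\cong\, \cR^\omega.
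	\]
	Thus every subalgebra of $A_1 \otimes A_2$ embeds in $\cR^\omega$.
\end{proof}

\begin{remk}\label{remk:R}
	The GNS representation of the faithful trace on the AF algebra $J$ extends faithfully to $F$ and generates a finite hyperfinite von Neumann algebra. Hence $F$ embeds in $\cR$. Using $F$ as its own cover in Proposition~\ref{prop:cover}, we see that every separable C*-algebra $D$ embeds in $A \otimes \cR$ for some separable unital MF algebra $A$. The case where $D$ is generated by the unilateral shift is Ozawa's theorem \cite{Oz}.
\end{remk}

\end{document}
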